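\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Thin position and handle slides for Heegaard diagrams of the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a genus $g$ Heegaard diagram of $S^3$ with $n$ crossings can be made standard by at most $2^{n^2C^{g^3}}$ handle slides, where $C$ is an absolute constant. This is a quantitative form of Waldhausen's theorem. It gives a bound of the same form on the number of Andrews--Curtis moves needed for a thickenable balanced presentation of the trivial group, which answers a question of Lackenby.
\end{abstract}
\maketitle

Waldhausen \cite{Wa} proved that $S^3$ has only one Heegaard splitting of each genus, so that any Heegaard diagram of $S^3$ can be made standard by handle slides. Scharlemann and Thompson \cite{ST1} reproved this by putting a spine of one handlebody in thin position and sliding its edges. Li \cite{Li} applied their technique to an arbitrary graph in $S^3$, and obtained from the level spheres an almost meridional planar surface that is either incompressible or strongly irreducible. Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW} then used Li's surface to find a meridian of bounded length.

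These arguments do not say how many slides Waldhausen's theorem requires. In genus two the number of crossings can be reduced monotonically \cite{HOT}, but this fails in genus three \cite{Mo}. Recently Lackenby \cite{La} pointed out that no explicit bound on the number of slides is known, and asked for an explicit bound in the resulting case of the Andrews--Curtis conjecture. We give both bounds here, by using the level planar surfaces of a graph to find meridians of bounded length in the two handlebodies at once.

\begin{definition}
A \emph{meridian system} for a handlebody is a set of disjoint curves in its boundary, bounding disjoint disks that cut it into balls. The system is \emph{minimal} if there is only one ball. A \emph{diagram} of a Heegaard splitting $S^3=V\cup_\Sigma W$ is a transverse pair $(\alpha,\beta)$ of minimal meridian systems for $V$ and $W$. It is \emph{standard} if the curves can be numbered so that $\alpha_i$ meets $\beta_i$ in one point and misses $\beta_j$ for $j\ne i$. A \emph{handle slide} replaces a curve of $\alpha$ or $\beta$ by its band sum with another curve of the same system, along an arc whose interior misses that system. Isotopies of the systems are not counted as moves. A \emph{reducing curve} is an essential simple closed curve in $\Sigma$ that bounds a disk in $V$ and a disk in $W$.
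\end{definition}

\begin{theorem}\label{Tslide}
There is an absolute constant $C$ with the following property. Let $(\alpha,\beta)$ be a diagram of a Heegaard splitting of $S^3$ of genus $g\ge1$, and suppose $\alpha\cap\beta$ consists of $n$ points. Then the splitting has a standard diagram $(\alpha',\beta')$ such that
\begin{enumerate}
\item $\alpha'\cup\beta'$ meets $\alpha\cup\beta$ in at most $2^{n^2C^{g^3}}$ points, and
\item $(\alpha,\beta)$ can be changed into $(\alpha',\beta')$ by at most $2^{n^2C^{g^3}}$ handle slides.
\end{enumerate}
\end{theorem}

Our main application concerns a presentation $\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ of the trivial group. An \emph{Andrews--Curtis move} replaces a relator $r_i$, viewed as an element of the free group, by $r_i^{-1}$, by $r_ir_j$ with $j\ne i$, or by $x_k^{\pm1}r_ix_k^{\mp1}$. Andrews and Curtis \cite{AC} conjectured that such moves can always turn the relators into $x_1,\dots,x_g$. The presentation is \emph{thickenable} if its 2-complex embeds piecewise linearly in a 3-manifold. In this case the conjecture follows from the Poincar\'e conjecture and Waldhausen's theorem. See \cite{La}, which also treats the stable version, where generators may be added.

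\begin{theorem}\label{TAC}
There is an absolute constant $C$ such that any thickenable presentation of the trivial group with $g$ generators and $g$ relators, of total length $\ell$, can be changed into $\langle x_1,\dots,x_g\mid x_1,\dots,x_g\rangle$ by at most $2^{\ell^2C^{g^3}}$ Andrews--Curtis moves.
\end{theorem}

No generator is added or replaced in Theorem~\ref{TAC}. The bound is singly exponential for fixed $g$, and it is at most $2^{2^{O(\ell^3)}}$ in general, since $g\le\ell$. By contrast, Bridson \cite{Br} and Lishak \cite{Ls} found trivializable presentations with a fixed number of generators for which the number of moves outgrows every tower of exponentials of fixed height. The constant $C$ is effective, but we have not evaluated it, and we do not claim that the bounds are sharp.

We put the diagram itself, viewed as a graph, in a position where it meets each level sphere in a bounded number of points. As in \cite{Li}, the proof then divides according to whether there is a thin level, and an innermost piece of a level sphere supplies the surface that we need. Our thin levels are those of a handle decomposition, in the sense of \cite{ST2}. The topological steps come from Casson and Gordon \cite{CG} and from the sweepout argument of Rubinstein and Scharlemann \cite{RS}, which Rieck \cite{Ri} applied to Waldhausen's theorem. The complexity that counts the steps is modeled on the width of Taylor and Tomova \cite{TT}. What is new is that each step can be performed at polynomial cost, while controlling only a graph and none of the disks involved.

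\begin{notation}
Let $\gamma$ be a set of disjoint simple closed curves in a surface $F$. We write $F/\gamma$ for the result of cutting $F$ along $\gamma$ and capping the new boundary curves with disks, which we call \emph{scars}. We write $F[\gamma]$ for the 2-complex obtained by attaching a disk to $F$ along each curve of $\gamma$. A curve is \emph{trivial} in $F$ if it bounds a disk in $F$, and \emph{essential} otherwise. A quantity is \emph{polynomially bounded} in some parameters if it is at most $(2+\text{their sum})^c$ for an absolute constant $c$.
\end{notation}

Let $h$ be the standard height function on $S^3$. Our graphs have finitely many smooth edges, and a closed curve with no vertex counts as one edge. They are in general position with respect to $h$. The \emph{trunk} of a graph is the largest number of points in which it meets a level sphere. A graph has \emph{size at most $N$} if its trunk and its number of edges are both at most $N$. A graph in a closed surface is \emph{filling} if its complement consists of open disks. Our starting position is provided by the following result of King.

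\begin{lemma}[King \cite{K1,K2}]\label{LKing}
There is an absolute constant $c$ such that any triangulation of $S^3$ with $t$ tetrahedra can be placed in general position so that $h$ has at most $2^{ct^2}$ critical points on the 1-skeleton.
\end{lemma}

Once a filling graph has small trunk, so does any other simple enough graph in the same surface.

\begin{lemma}\label{Lfollow}
Let $\Lambda$ be a filling graph of size at most $N$ in a closed surface $\Sigma\subset S^3$, and let $\Lambda'\supset\Lambda$ be a graph in $\Sigma$ with at most $I$ edges. After an isotopy of $\Sigma$ fixing $\Lambda$, the size of $\Lambda'$ is polynomially bounded in $N$ and $I$.
\end{lemma}

\begin{proof}
In each complementary disk of $\Lambda$ choose a small subdisk, close to the boundary, on which $h$ is a linear coordinate. Isotope the part of $\Lambda'$ in the complementary disk so that it consists of a polygonal graph in the subdisk and at most $2I$ arcs joining this graph to $\Lambda$. We can draw the polygonal graph with polynomially many segments. We can draw the arcs parallel and very close to the boundary, so that each follows each edge of $\Lambda$ at most twice and turns at most $2N$ corners. Each arc then has trunk $O(N)$.
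\end{proof}

Until the end of Lemma~\ref{Lreduce} we fix a Heegaard splitting $S^3=V\cup_\Sigma W$ of genus $g\ge2$, and a filling graph $\Lambda\subset\Sigma$ of size at most $N$ that contains meridian systems for $V$ and for $W$.

\begin{definition}
An \emph{ordered diagram} consists of meridian systems $A$ for $V$ and $B$ for $W$, not necessarily minimal, and a linear order on $A\cup B$ such that $a\cap b=\emptyset$ whenever $a\in A$, $b\in B$ and $b<a$. Its \emph{length} is the number of edges of the graph $\Lambda\cup A\cup B$.

Cut the order at some point. The curves of $B$ before the cut and the curves of $A$ after the cut are mutually disjoint. If $\gamma$ is their union, we call $\Sigma/\gamma$ a \emph{level}. The first and last levels are unions of spheres. For a closed surface $F$, let $q(F)$ be the sum of the squares of the genera of its components, and put
\[
\Phi=\sum_{a\in A}\big(q(\text{level just after }a)-q(\text{level just before }a)\big).
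\]
The ordered diagram is \emph{reduced} if
\begin{enumerate}
\item no sphere component of a level has both a scar from $A$ and a scar from $B$, and
\item each $a\in A$ is essential in the level just after it, and each $b\in B$ is essential in the level just before it.
\end{enumerate}
\end{definition}

Every term of $\Phi$ is a nonnegative integer, and $\Phi=g^2$ if all of $A$ precedes all of $B$. Since $q$ vanishes on the first and last levels, $\Phi$ is also the total decrease of $q$ across the curves of $B$. So the definitions are symmetric under interchanging $V$ and $W$ and reversing the order.

\begin{lemma}\label{Lclean}
Given an ordered diagram of length $I$, either
\begin{enumerate}
\item there is a reducing curve whose number of intersections with $\Lambda$ is polynomially bounded in $I$, or
\item deleting some curves gives a reduced ordered diagram with the same value of $\Phi$.
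\end{enumerate}
\end{lemma}

\begin{proof}
First delete the curves that are trivial in $\Sigma$. We still have meridian systems, and the levels lose only spheres.

Suppose a sphere component of a level has scars of both kinds. Join its scars from $A$ by a tree that misses the other scars and crosses each edge of $\Lambda\cup A\cup B$ at most once. Let $\rho$ be the boundary of a neighborhood of these scars and the tree. Then $\rho$ cobounds a planar subsurface of $\Sigma$ with copies of curves of $A$, and another with copies of curves of $B$. So it bounds disks in $V$ and in $W$. A disk in $\Sigma$ bounded by $\rho$ would contain one of the two planar surfaces, and some curve of $A\cup B$ would be trivial. Hence $\rho$ is a reducing curve and (1) holds.

Suppose there is no such sphere, and that $a\in A$ is trivial in the level just after it. Then the level just before $a$ has a sphere component that contains one scar of $a$, and this sphere has no scars from $B$. Thus $a$ and copies of later curves of $A$ bound a planar subsurface of $\Sigma$ that misses all earlier curves of $B$. It follows that the two sides of the disk bounded by $a$ lie in different balls of $V$, and that surgery on $a$ only adds a sphere to each earlier level. So we can delete $a$ without changing $\Phi$. The same applies to $B$, and we repeat these steps until (1) or (2) holds.
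\end{proof}

An ordered diagram gives a handle decomposition of $S^3$. For each cut, thicken $V$ slightly, remove neighborhoods of the disks bounded by the later curves of $A$, and add neighborhoods of the disks bounded by the earlier curves of $B$. With suitable thicknesses, these manifolds increase as the cut moves forward, and their boundaries are the levels. A curve of $A$ contributes a 1-handle and a curve of $B$ contributes a 2-handle. Apart from its scars, each level is a copy of a subsurface of $\Sigma$, and it can be taken as close to $\Sigma$ as we wish.

Form a directed graph whose vertices are the handles, with an edge for each component of a level, running from the handle that creates this component to the next handle that alters it. There is a map from $S^3$ onto this graph with connected fibers, so the graph is a tree. If two consecutive handles are not joined by an edge, they act on different components, and we may exchange them without affecting the tree or $\Phi$. Hence we may use any linear order compatible with the directed tree.

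Now suppose the ordered diagram is reduced. Call a component of a level \emph{thin} if its edge runs from a 2-handle to a 1-handle, and \emph{thick} if its edge runs from a 1-handle to a 2-handle. A thin component has scars of both kinds, so its genus is positive. Each 1-handle has a single outgoing edge. This is not a sphere, so it is either thick or leads to another 1-handle. The dual statement holds for 2-handles. Therefore the thin components cut $S^3$ into \emph{blocks} $M=C_-\cup_HC_+$, where $H$ is a thick component, $C_-$ is a compression body containing the 1-handles of the block, and $C_+$ is a compression body containing its 2-handles. The boundary of $M$ consists of thin components.

The next lemma is the only place where the level spheres are used.

\begin{lemma}\label{Lweak}
Given a reduced ordered diagram of length $I$, there are a block $M=C_-\cup_HC_+$ and disjoint essential simple closed curves $a,b\subset H$, missing the scars, such that
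\begin{enumerate}
\item $a$ is null-homotopic in $C_-$ and $b$ is null-homotopic in $C_+$, and
\item the number of edges of $\Lambda\cup A\cup B\cup a\cup b$ is polynomially bounded in $N$ and $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, bounded means polynomially bounded in $N$ and $I$. By Lemma~\ref{Lfollow} we may assume $\Lambda\cup A\cup B$ has bounded size. For a thick component $H$, let $\Lambda_H$ be the union of the boundaries of the scars and the copy of $\Lambda\cup A\cup B$ outside the scars. We take the levels so close to $\Sigma$ that every $\Lambda_H$ has bounded size.

We will use the following observation twice. Let $F\subset S^3$ be a closed connected surface on which $h$ has finitely many critical points, each nondegenerate or of birth-death type. Cut $F$ along a regular level between each two consecutive critical values. If all the cutting curves are trivial, then one piece has the same genus as $F$. A piece with at most one critical point is planar. A piece with two critical points has Euler characteristic at least $-2$ and at least two boundary curves, so its genus is at most one. Hence some regular level curve is essential in $F$ in each of the following cases: $F$ has positive genus and the critical values are distinct, or $F$ has genus at least two and no three critical points have the same height.

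We first choose the block. If there is no thin component, then $M=S^3$ and $H=\Sigma$. Otherwise, put the thin components in general position. By the observation, some level sphere $S$ is transverse to them and meets one of them in an essential curve. Take such a curve that is innermost in $S$ among the curves essential in any thin component. It bounds a disk $E\subset S$ whose interior meets the thin components only in trivial curves. Cut $E$ along these curves, and let $P$ be the planar surface that contains $\partial E$. We take $M$ to be the block containing $P$. All level spheres close to $S$ contain a planar surface with the same properties.

Next we construct an isotopy $e_s$ of $M$, $s\in[-1,1]$, fixed near $\partial M$, with $e_0$ the identity. Let $D\subset C_-$ be the cocore of the 1-handle that creates $H$. Its boundary is essential in $H$, since the ordered diagram is reduced. We place $\partial D$ parallel and close to the corresponding curve of $\Lambda_H$. Then $\partial D$ has bounded trunk $T$ and crosses $\Lambda_H$ in a bounded number $k$ of points. Choose a tiny disk $D_0$ in the interior of $D$, close to a point of $\partial D$. Join the $k$ points to $D_0$ by disjoint arcs in $D$ that run parallel and close to $\partial D$. The union of these arcs has trunk $O(kT)$.

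Choose a family of disks $D'$ shrinking from $D$ to $D_0$, such that $\partial D'$ always meets each of the arcs once. Let $D\times[-\epsilon,\epsilon]$ be a very thin product neighborhood of $D$ in $C_-$. As $s$ decreases from $0$, push $H$ into this neighborhood, replacing the annulus $\partial D\times[-\epsilon,\epsilon]$ by
\[
\big(\partial D'\times[-\epsilon,\epsilon]\big)\ \cup\ \big(\overline{D-D'}\times\{\pm\epsilon\}\big),
\]
with corners rounded. Each of the $k$ strands of $\Lambda_H$ across the annulus is drawn out into a finger, made of two parallel copies of part of one of our arcs and a short tip. The rest of $\Lambda_H$ does not move. Finally, turn $D_0$ inside a small ball until it is horizontal, which adds $O(k)$ to the trunk. Thus $e_s(\Lambda_H)$ has bounded trunk for all $s\in[-1,0]$, however complicated the interior of $D$ may be, and $e_{-1}(\partial D)$ is a regular level curve of $e_{-1}(H)$. For $s\in[0,1]$ we do the same with the core of the next 2-handle attached to $H$.

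The arcs and tips can be chosen so that the order of contact of the edges of $e_s(\Lambda_H)$ with level spheres is at most an absolute constant. So the trunk stays bounded under any sufficiently small smooth perturbation of the isotopy. By Cerf theory \cite{Ce}, we may then assume that each function $h\circ e_s|_H$ is Morse with distinct critical values, except for finitely many $s$, at which there is a single birth-death point or a single pair of critical points at the same height.

Call a regular level curve of $h\circ e_s|_H$ a \emph{lower curve} at time $s$ if it is essential in $H$ and null-homotopic in $C_-$. Define \emph{upper curves} in the same way using $C_+$. There is a lower curve at time $-1$ and an upper curve at time $1$. We claim that at every time $s$ there is a lower or an upper curve.

Suppose first that there is no thin component. Since $g\ge2$, the observation gives a level sphere that is transverse to $e_s(H)$ and meets it in an essential curve. Take an essential curve that is innermost in this sphere. The planar surface just inside it lies on one side of $e_s(H)$, and its other boundary curves are trivial. So the curve is lower or upper.

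Now suppose there is a thin component. After changing the height of $S$ slightly, we may assume $P$ is transverse to $e_s(H)$. Cut $P$ along $e_s(H)$. If all the cutting curves were trivial in $e_s(H)$, the piece containing $\partial E$ would show that $\partial E$ is null-homotopic in $e_s(C_-)$ or $e_s(C_+)$. This is impossible, because each component of the negative boundary of a compression body is $\pi_1$-injective. So we may take a cutting curve that is essential in $e_s(H)$ and is innermost in $E$ among such curves. The other boundary curves of the piece of $P$ just inside it are trivial in $e_s(H)$ or in $\partial M$. Hence this curve is lower or upper, and the claim holds.

Regular level curves persist under small changes of $s$. So the times with a lower curve and the times with an upper curve form two nonempty open sets that cover $[-1,1]$. At some time, therefore, there are a lower curve $a$ and an upper curve $b$. Changing their heights slightly, we may assume they are distinct and transverse to $\Lambda_H$. They are disjoint, being level curves of one function. Each meets $\Lambda_H$ in a bounded number of points, because $e_s(\Lambda_H)$ has bounded trunk. Finally we push $a$ and $b$ off the scars, replacing each arc in a scar by an arc that runs just outside its boundary. The number of intersections remains bounded.
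\end{proof}

Our next task is to insert $a$ and $b$ into the ordered diagram. Suppose $A_0$ is a set of curves of $A$ that are consecutive in the order. Let $A_-$ and $A_+$ be the sets of curves of $A$ before and after $A_0$, and let $B_-$ be the set of curves of $B$ before $A_0$.

\begin{lemma}\label{Linsert}
Let $a\subset\Sigma$ be a simple closed curve that is disjoint from $A_+\cup B_-$ and null-homotopic in $\Sigma[A_0\cup A_+]$. Then we can change $A_-$ and $A_0$ to obtain an ordered diagram, with the same value of $\Phi$, in which $a$ is the last curve of $A_0$. The new length is polynomially bounded in the number of edges of $\Lambda\cup A\cup B\cup a$.
\end{lemma}

\begin{proof}
Let $F=\Sigma/(A_0\cup A_+)$, and let $Y$ be obtained from $\Sigma\times[0,1]$ by attaching 2-handles along $(A_0\cup A_+)\times\{0\}$. We identify $\Sigma$ with $\Sigma\times\{1\}$. Each curve of $A_0\cup A_+$ bounds a disk in $Y$, and cutting $Y$ along these disks gives $F\times[0,1]$. Each curve of $A_-$ lies in the boundary of a vertical annulus, disjoint from the disks. Take a null-homotopy of $a$ in $Y$ that is transverse to the disks and annuli, and remove its circles of intersection with the disks.

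Suppose $a$ meets $A$. An outermost arc of intersection cuts off a subarc $a'$ of $a$ whose interior misses $A$ and whose ends lie on the same side of one curve $\gamma\in A_-\cup A_0$. In $F$, the arc $a'$ is homotopic rel endpoints into $\gamma$ or into a scar bounded by $\gamma$. Surgery of $\gamma$ along $a'$ gives two curves $\gamma'$ and $\gamma''$, and one of them is trivial in $F$. This is clear if $\gamma$ bounds a scar or is trivial in $F$. Otherwise the two curves are homotopic to consecutive powers of $\gamma$, and it follows because an essential simple closed curve is not a proper power. Say $\gamma'$ is trivial in $F$.

Replace $\gamma$ by $\gamma'$ and $\gamma''$, placed consecutively in the order. The three curves bound a pair of pants, so we again have a meridian system. Since $a'$ misses $B_-$, we again have an ordered diagram. The levels after $\gamma$ are unchanged. Consider a level that comes before both $\gamma$ and $A_0$. It is obtained from $F$ by surgery on curves disjoint from $\gamma'$, so $\gamma'$ is trivial in it, and the replacement only adds a sphere to it. The terms of $\Phi$ telescope over any set of consecutive curves of $A$. Applying this to $\{\gamma',\gamma''\}$ if $\gamma\in A_-$, and to $A_0$ otherwise, we see that $\Phi$ is unchanged.

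The hypotheses on $a$ still hold, and $a$ now meets $A$ in fewer points. After repeating this step, $a$ is disjoint from $A$, and hence trivial in $F$. We add $a$ as the last curve of $A_0$. Again this only adds a sphere to each level before $A_0$. The number of steps is at most the original number of points of $a\cap A$, and each step adds two parallel copies of a subarc of $a$. This gives the bound on the length.
\end{proof}

\begin{lemma}\label{Lreduce}
There is a reducing curve that meets $\Lambda$ in at most $N^{c^{g^2}}$ points, where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Start with parallel copies of the meridian systems in $\Lambda$, ordered so that $A$ precedes $B$. Then $\Phi=g^2$. We will show that any reduced ordered diagram of length $I$ can be replaced by an ordered diagram with smaller $\Phi$, whose length is polynomially bounded in $N$ and $I$. Since $\Phi\ge0$, if we alternate this step with Lemma~\ref{Lclean}, we must find a reducing curve after at most $g^2$ steps. The stated bound follows.

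Take $M=C_-\cup_HC_+$, $a$ and $b$ from Lemma~\ref{Lweak}. The handles of $M$ span a connected subgraph of the directed tree. So we may reorder the diagram so that the 1-handles of $M$ form a consecutive set $A_0$, followed immediately by the set $B_0$ of its 2-handles. Let $A_-$ and $B_-$ be the earlier curves, and $A_+$ and $B_+$ the later ones. Let $X_B$ and $X_A$ be the unions of the scars in $H$ that come from $B_-$ and from $A_+$ respectively.

We know that $a$ is null-homotopic in $H[A_0]$, but the homotopy may cross $X_B$. We correct this as follows. By Dehn's lemma $a$ bounds a disk in $C_-$, which we may assume meets the disks bounded by $A_0$ only in arcs. These arcs cut it into smaller disks, whose boundaries are disjoint trivial circles in $H/A_0$. Each component of $H/A_0$ contains a complementary region $R$ of the circles such that every circle in that component bounds a disk missing $R$. If every scar in $X_B$ lies in one of these regions, then $a$ is null-homotopic in $(H-X_B)[A_0]$.

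To achieve this, join each scar in $X_B$ to the region $R$ of its component by an arc that misses $A_0$ and the other scars. By following a spanning forest of the dual graph, we can make these arcs disjoint, with each crossing each edge of $\Lambda\cup A\cup B\cup a\cup b$ at most once. Apply to $a$ and $b$ the isotopy of $H$ that slides a small disk from the far end of each arc back onto the scar. It is fixed on $A_0$, and it carries the regions $R$ to regions that contain the scars. Each point where $a\cup b$ crosses an arc produces one finger, running along the arc and around the scar. So the number of edges is still polynomially bounded.

Now do the same for $b$, $B_0$ and $X_A$, using arcs that miss $X_B$. This changes $a$ only by an isotopy in $H-X_B$. At the end $a$ and $b$ are disjoint essential curves in $H$ that miss the scars, $a$ is null-homotopic in $\Sigma[A_0\cup A_+]$, and $b$ is null-homotopic in $\Sigma[B_-\cup B_0]$.

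By Lemma~\ref{Linsert} we can make $a$ the last curve of $A_0$. This does not change $A_+$ or $B$, so the symmetric version of the lemma makes $b$ the first curve of $B_0$. Since $a$ and $b$ are disjoint, we may exchange them in the order. The only term of $\Phi$ that changes is that of $a$, which goes from
\[
u=q(H)-q(H/a)\qquad\text{to}\qquad u'=q(H/b)-q\big(H/(a\cup b)\big).
\]
It remains to check that $u'<u$. Let $p$ be the genus of $H$. Since $b$ is essential, every component of $H/b$ has genus less than $p$.

Suppose $a$ is nonseparating in $H$, so that $u=2p-1$. Then $a$ is also nonseparating in its component of $H/b$. Otherwise $H/a$ and $H/b$ would be connected and $H/(a\cup b)$ would have two components, which would give two edges from $b$ to $a$ in the directed tree of the new ordered diagram. Hence $u'\le 2p-3$. Now suppose $a$ separates $H$ into sides of genera $p_1,p_2\ge1$, with $b$ on the second side. Then $u=2p_1p_2$. In its component of $H/b$, the curve $a$ has sides of genera $p_1$ and $p_2'<p_2$, so $u'=2p_1p_2'<u$.
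\end{proof}

We also need the usual disk surgery argument, with a count of its steps. Let $\delta$ be a minimal meridian system for a handlebody $U$ of genus $g$. Cutting $\partial U$ along $\delta$ gives a planar surface with two copies of each $\delta_j$ in its boundary. An \emph{exchange} replaces some $\delta_j$ by a curve in this planar surface that separates the two copies of $\delta_j$. The result is a minimal meridian system. An exchange is achieved by at most $2g$ handle slides, namely the slides of $\delta_j$ over the other boundary curves on one side of the new curve.

\begin{lemma}\label{Lexchange}
Let $\delta$ and $\delta'$ be minimal meridian systems for $U$ that meet transversely in $I$ points. Then $\delta$ can be changed into $\delta'$ by at most $I+g$ exchanges. Each new curve is either a curve of $\delta'$, or the union of an arc of the current system and an arc parallel to part of $\delta'$.
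\end{lemma}

\begin{proof}
A minimal system is a basis for the kernel of $H_1(\partial U;\mathbb Z_2)\to H_1(U;\mathbb Z_2)$. A curve disjoint from $\delta$ separates the two copies of $\delta_j$ exactly when its class has nonzero coefficient on $\delta_j$. If the systems meet, an outermost arc in a disk bounded by a curve of $\delta'$ gives a surgery on some $\delta_j$. The classes of the two resulting curves add up to that of $\delta_j$, so one of them can be exchanged for $\delta_j$. This reduces the number of intersections. When the systems are disjoint, the exchange property of bases lets us bring in the curves of $\delta'$ one at a time.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{Tslide}]
We first prove the following statement by induction on $g$. Suppose a Heegaard surface $\Sigma\subset S^3$ of genus at most $g$ contains a filling graph $\Lambda$ of size at most $N$, and $\Lambda$ contains meridian systems for both sides. Then there is a standard diagram meeting $\Lambda$ in at most $N^{e(g)}$ points, where $e(g)=c^{1^2+2^2+\dots+g^2}$ and $c$ is a large absolute constant.

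If $\Sigma$ is a torus, take parallel copies of an essential curve from each meridian system. These can be isotoped to meet once. While they meet more than once, push the first curve across an innermost bigon. Each push removes two crossings and adds one arc parallel to the second curve, so the result is polynomially bounded in $N$.

Suppose the genus is at least two. By Lemma~\ref{Lreduce} there is a reducing curve $\rho$ meeting $\Lambda$ in at most $N^{c_1^{g^2}}$ points, for an absolute constant $c_1$. Apply Lemma~\ref{Linsert} to $\rho$ with $A_0=A$, and then its symmetric version with $B_0=B$. This gives meridian systems $A$ and $B$ disjoint from $\rho$. By Lemma~\ref{Lfollow}, we may assume $\Lambda\cup A\cup B\cup\rho$ has size at most $N^{c_2^{g^2}}$ for an absolute constant $c_2$.

The disks bounded by $\rho$ form a sphere, so they cut $V$ into handlebodies $V_1,V_2$ and $W$ into handlebodies $W_1,W_2$, where each $V_i\cup W_i$ is a ball by Alexander's theorem. The complement of $V_1$ is obtained by gluing the ball $V_2\cup W_2$ to $W_1$ along a disk, and similarly for $V_2$. Thus each $\Sigma_i=\partial V_i$ is a Heegaard surface of $S^3$ of smaller genus. The part of $\Lambda\cup A\cup B\cup\rho$ in $\Sigma_i$ is a filling graph, which has the disk bounded by $\rho$ as a complementary region, and it contains meridian systems for both sides. By induction, $\Sigma_i$ has a standard diagram meeting this graph in at most $N^{c_2^{g^2}e(g-1)}$ points. Push the diagram radially off the disk bounded by $\rho$, so that each arc in the disk is replaced by an arc running at most once around $\rho$. The curves now lie in $\Sigma$ and bound disks in $V_i$ and $W_i$. The two diagrams together form a standard diagram for $\Sigma$. It meets $\Lambda$ in at most $N^{c^{g^2}e(g-1)}$ points if $c$ is large enough. This completes the induction.

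Now let $(\alpha,\beta)$ be as in the theorem. Since $H_1(S^3)=0$, each curve of $\alpha$ meets $\beta$, so $g\le n$. Triangulate $\Sigma$ with $O(n)$ triangles so that its 1-skeleton $\Lambda$ contains $\alpha\cup\beta$. Coning over the meridian disks and the two remaining balls, and then subdividing, we extend this to a triangulation of $S^3$ with $O(n)$ tetrahedra. By Lemma~\ref{LKing}, we can place it so that $\Lambda$ has trunk $2^{O(n^2)}$. Rounding the corners of $\Sigma$ changes $\Lambda$ only near its vertices and adds $O(n)$ to the trunk. So we may take $N=2^{O(n^2)}$. Since $e(g)\le c^{g^3}$, part (1) follows.

If $I$ is the bound in part (1), then Lemma~\ref{Lexchange}, applied to $V$ and to $W$, changes $(\alpha,\beta)$ into $(\alpha',\beta')$ by at most $4g(I+g)$ handle slides. After increasing $C$, part (2) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TAC}]
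The presentation complex is contractible. By the Poincar\'e conjecture \cite{MT}, its regular neighborhood in a 3-manifold is a ball, which we cap off to get $S^3$. Let $V$ be a regular neighborhood of the 1-skeleton, with meridians $\alpha_1,\dots,\alpha_g$ dual to the generators. The 2-cells meet $\partial V$ in curves $\beta_1,\dots,\beta_g$, and the crossings of $\beta_j$ with $\alpha$ spell $r_j$. Then $(\alpha,\beta)$ is a diagram of $S^3$ with $\ell$ crossings. Let $(\alpha',\beta')$ be the standard diagram given by Theorem~\ref{Tslide}, and let $I$ be the bound in part (1) of that theorem. It suffices to find a sequence of moves whose length is polynomially bounded in $I$.

A closed curve in $\partial V$, with a starting point and an orientation, spells a word in the generators by its crossings with $\alpha$. Changing the starting point or the orientation costs a number of moves linear in the length of the word. Multiplying a relator on either side by $wr^{\pm1}w^{-1}$, where $r$ is another relator, costs $O(|w|+1)$ moves. A transposition of two relators costs $O(1)$ moves.

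Change $\beta$ into $\beta'$ by the exchanges of Lemma~\ref{Lexchange}. Each exchange adds at most one arc or curve parallel to $\beta'$, so all the intermediate systems meet $\alpha$ in polynomially many points. Suppose an exchange replaces $\delta_j$ by $\gamma$. Then $\gamma$ cobounds a planar surface with one copy of $\delta_j$ and at most $2g-2$ copies of other curves of the current system. Join a point of $\gamma$ to these curves by paths in the planar surface that are disjoint except at their common starting point, each crossing $\alpha$ polynomially many times. This expresses the word of $\gamma$ as a product of conjugates of the current relators and their inverses. The $j$th relator occurs exactly once, and the conjugating words have polynomially bounded length. So each exchange is realized by polynomially many moves, and we may assume the relators are the words of $\beta'$.

Fix a base point in $\partial V$ away from all the curves. Each minimal meridian system for $V$ has a dual basis of $\pi_1(V)$, defined up to inverting and reordering its elements. The curve $\beta_i'$ crosses $\alpha_i'$ once and misses the other curves of $\alpha'$. Join it to the base point by a path that misses $\alpha'$ and crosses $\alpha$ polynomially many times. After conjugating by the words of these paths, the relators form the basis dual to $\alpha'$.

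Finally, change $\alpha'$ into $\alpha$ by the exchanges of Lemma~\ref{Lexchange}, keeping the curves away from the base point. Suppose an exchange replaces $\delta_j$ by $\gamma$, and let $y_1,\dots,y_g$ be the basis dual to the old system. Let $Q$ be the side of $\gamma$, in the planar surface, that does not contain the base point. The new dual basis contains $y_j^{\pm1}$. Each other element is obtained from $y_i$ by multiplying by $y_j^{\pm1}$ once, on the left or the right, for each copy of $\delta_i$ in $Q$. So each exchange is realized by $O(g)$ moves. At the end the relators form the basis dual to $\alpha$, and $O(g)$ further moves turn them into $x_1,\dots,x_g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J. J. Andrews and M. L. Curtis, \emph{Free groups and handlebodies}, Proc. Amer. Math. Soc. \textbf{16} (1965), 192--195.

\bibitem{Br} M. R. Bridson, \emph{The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

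\bibitem{CG} A. J. Casson and C. McA. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987), 275--283.

\bibitem{Ce} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{39} (1970), 5--173.

\bibitem{HOT} T. Homma, M. Ochiai and M. Takahashi, \emph{An algorithm for recognizing $S^3$ in 3-manifolds with Heegaard splittings of genus two}, Osaka J. Math. \textbf{17} (1980), 625--648.

\bibitem{K1} S. A. King, \emph{The size of triangulations supporting a given link}, Geom. Topol. \textbf{5} (2001), 369--398.

\bibitem{K2} S. A. King, \emph{How to make a triangulation of $S^3$ polytopal}, Trans. Amer. Math. Soc. \textbf{356} (2004), 4519--4542.

\bibitem{La} M. Lackenby, \emph{The stable Andrews--Curtis conjecture and thickenable presentations of the trivial group}, arXiv:2606.06122.

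\bibitem{Li} T. Li, \emph{Thin position and planar surfaces for graphs in the 3-sphere}, Proc. Amer. Math. Soc. \textbf{138} (2010), 333--340.

\bibitem{Ls} B. Lishak, \emph{Balanced finite presentations of the trivial group and geometry of four-dimensional manifolds}, J. Topol. Anal. \textbf{9} (2017), 363--378.

\bibitem{MSTW} J. Matou\v{s}ek, E. Sedgwick, M. Tancer and U. Wagner, \emph{Embeddability in the 3-sphere is decidable}, J. ACM \textbf{65} (2018), Art. 5.

\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. \textbf{3}, Amer. Math. Soc., 2007.

\bibitem{Mo} O. Morikawa, \emph{A counterexample to a conjecture of Whitehead}, Math. Sem. Notes Kobe Univ. \textbf{8} (1980), 295--298.

\bibitem{Ri} Y. Rieck, \emph{A proof of Waldhausen's uniqueness of splittings of $S^3$ (after Rubinstein and Scharlemann)}, Geom. Topol. Monogr. \textbf{12} (2007), 277--284.

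\bibitem{RS} H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3-manifolds}, Topology \textbf{35} (1996), 1005--1026.

\bibitem{ST1} M. Scharlemann and A. Thompson, \emph{Thin position and Heegaard splittings of the 3-sphere}, J. Differential Geom. \textbf{39} (1994), 343--357.

\bibitem{ST2} M. Scharlemann and A. Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. \textbf{164} (1994), 231--238.

\bibitem{TT} S. A. Taylor and M. Tomova, \emph{Additive invariants for knots, links and graphs in 3-manifolds}, Geom. Topol. \textbf{22} (2018), 3235--3286.

\bibitem{Wa} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology \textbf{7} (1968), 195--203.

\end{thebibliography}

\end{document}
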